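\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,parskip}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Total curvature of noncollapsed manifolds]
{Index theory and the total curvature of noncollapsed manifolds with a lower Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the noncollapsed form of Yau's conjecture on the integral of scalar curvature for spin manifolds of every dimension: lower bounds on Ricci curvature and volume give an a priori $L^1$ bound on the Ricci tensor. Without the spin assumption we obtain the bound up to a logarithm. The new ingredient is a way to turn large total scalar curvature into large pointwise scalar curvature by passing to a spacelike graph in a Lorentzian cone.
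\end{abstract}
\maketitle

\section{Introduction}

By the Cohn-Vossen inequality, a complete open surface of nonnegative curvature has total curvature at most $2\pi$. S.-T.~Yau~\cite[Problem 9]{Yau} asked for an analogue in dimension $n$: does $r^{2-n}\int_{B_r(p)}\scal$ stay bounded on a complete manifold with $\Ric\ge 0$? The local version asks for a uniform bound on the integral of $\scal$, or equivalently of $|\Ric|$, over unit balls in manifolds with $\Ric\ge -(n-1)$.

T.~Hao and J.~Zhu~\cite{HZ} recently found a counterexample to the conjecture as Yau stated it. This leaves the noncollapsed form, in which the volume is bounded below; see A.~Naber's survey~\cite{Nab}. We settle it for spin manifolds.

\begin{thm}\label{thm: main}
Let $M$ be a complete $n$-manifold with $\Ric\ge -(n-1)$ and $\vol B_1(p)\ge v>0$. If either $B_2(p)$ or the universal cover of $M$ is spin, then
\[
\int_{B_1(p)}|\Ric|\le C(n,v).
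\]
\end{thm}

Smoothings of a two-dimensional cone show that there is no such bound in $L^q$ with $q>1$. Rescaling gives the following answer to Yau's question. It applies, for example, to all complete metrics on $\R^n$ with $\Ric\ge0$ and Euclidean volume growth.

\begin{cor}\label{cor: Yau}
Let $M$ be a complete $n$-manifold with spin universal cover, $\Ric\ge 0$, and $\vol B_r(p)\ge vr^n$ for all $r>0$, where $v>0$. Then $\int_{B_r(p)}\scal\le C(n,v)\,r^{n-2}$ for all $r>0$.
\end{cor}

We are not able to remove the spin assumption from Theorem~\ref{thm: main}. Dropping it costs at most a logarithm.

\begin{cor}\label{cor: log}
If $M$ is any complete $n$-manifold with $\Ric\ge -(n-1)$ and $\vol B_1(p)\ge v>0$, then for every $a>1$
\[
\int_{B_1(p)}\frac{|\Ric|}{\log^{a}(2+|\Ric|)}\le C(n,v,a).
\]
\end{cor}

On a closed manifold, any obstruction to positive scalar curvature can replace both the spin and the volume assumptions.

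\begin{thm}\label{thm: closed}
Let $M$ be a closed $n$-manifold that has no metric of positive scalar curvature. Then every metric on $M$ with diameter $d$ and $\Ric\ge -(n-1)\lambda^2$, where $\lambda\ge 0$, satisfies
\[
\frac{1}{\vol M}\int_M\scal\ \le\ n(n-1)\,\lambda^2\left(e^{n\lambda d}-1\right).
\]
\end{thm}

The strategy comes from I.~Belegradek's paper~\cite{Bel} on spaces of nonnegatively curved metrics. There a manifold $V$ is replaced by a convex hypersurface in $V\times\R$, whose curvature is controlled by the Gauss equation. A compact piece of the hypersurface is then doubled, so that index theory on closed manifolds applies. We borrow this scheme, though none of the results of~\cite{Bel}.

We make the factor $\R$ timelike, which reverses a sign in the Gauss equation. Bending a graph then removes scalar curvature from where it is concentrated and deposits it elsewhere. Convexity is weakened to the condition that the principal curvatures lie in the cone $\Gamma_2=\{\sigma_1>0,\ \sigma_2>0\}$, where $\sigma_k$ is the $k$th elementary symmetric function. For a function $\f$ on $(M,g)$ with $|\nabla\f|<1$ set
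\[
g_\f=e^{2\f}(g-d\f^2).
\]
The main step is the next theorem, which involves neither spin structures nor volume bounds.

\begin{thm}\label{thm: graph}
For every $n$ and $R\ge 20$ there is $C=C(n,R)$ with the following property. Let $(M,g)$ be a complete $n$-manifold with $\Ric\ge-\frac{n-1}{10}$ and $\int_{B_R(p)}|\Ric|>C$. Then there are an open set $U$ with $B_R(p)\subset U\subset B_{11R}(p)$ and a smooth function $\f\colon U\to(-\infty,-1)$ with $|\nabla\f|<1$ such that
\begin{itemize}
\item[(i)] $\f\le -R$ on $B_R(p)$, and $\{\f\le c\}$ is compact for each $c<-1$,
\item[(ii)] $\scal(g_\f)\ge\frac12e^{-2\f}$ and $\scal(g_\f)\,g_\f\ge\frac12\,g$,
\item[(iii)] in the metric $g_\f$, the eigenvalues of $\Hess e^{2\f}+2g_\f$ lie in $\Gamma_2$.
\end{itemize}
\end{thm}

Here is an outline of the proof of Theorem~\ref{thm: main}. The metric $g_\f$ is induced on the graph of $\f$ in the Lorentzian cone over $M$. After rescaling, the lower Ricci bound says that the cone has positive energy density in every timelike direction. A theorem of C.~Gerhardt~\cite{Ger} yields a graph on which, over a long range of heights, $\sigma_2$ is half of the energy density. By the Gauss equation the other half becomes scalar curvature.

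A barrier built from Laplacian comparison keeps the graph high far from $p$. If it is also high somewhere near $p$, the divergence structure of $\sigma_2$ bounds the integral of $|\Ric|$. Otherwise the graph has a deep well near $p$, as in Theorem~\ref{thm: graph}. By (iii), the product of the well with a Euclidean space contains a mean convex domain, which can be doubled. The volume bound provides a map of nonzero degree to a sphere, and by (ii) its differential is small compared with the scalar curvature. This contradicts the index theorem.

We now compare with earlier work. Under a lower bound on sectional curvature, A.~Petrunin~\cite{Pet} bounded the total scalar curvature of a unit ball with no volume assumption; see~\cite{Li} for extensions. Under a lower Ricci bound there are results in dimension three~\cite{Xu, Zhu, MW} and for K\"ahler manifolds~\cite{Liu}. Further references can be found in~\cite{HZ, Hu}. To our knowledge, for $n\ge 4$ Theorem~\ref{thm: main} is new even for balls of almost maximal volume. On such balls Bochner's formula controls $\Ric(\nabla u,\nabla u)$ for almost linear harmonic functions $u$, but their gradients may degenerate exactly where the curvature concentrates.

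Graphs have long been used to modify scalar curvature, notably by T.~Aubin~\cite{Aub} and by R.~Schoen and Yau~\cite{SY}. The index obstruction that we use is due to M.~Gromov and H.~B.~Lawson~\cite{GL}.

{\bf Convention:} throughout, $n\ge 2$, the manifold $M$ is connected, and spin manifolds are oriented. We write $C(\dots)$ for constants that depend only on the listed quantities.

{\bf Structure of the paper.}
Section~\ref{sec: graphs} collects identities for spacelike graphs, a local integral estimate, and the existence theorem. Theorem~\ref{thm: graph} is proved in Section~\ref{sec: well}, and the remaining results are deduced in Section~\ref{sec: main}.

\section{Spacelike graphs in a Lorentzian cone}\label{sec: graphs}

Let $\rho$ be a smooth function on $(M,g)$, and give $M\times\R$ the Lorentzian metric
\[
\bar g=e^{2(t+\rho)}(g-dt^2).
\]
The function $\rho$ is needed only for a barrier, and it will vanish in the region of interest. Where $\rho=0$, the substitution $r=e^t$ turns $\bar g$ into the cone metric $-dr^2+r^2g$.

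For a smooth function $\f$ on $M$ with $|\nabla\f|<1$ put
\[
W=(1-|\nabla\f|^2)^{-1/2},\qquad X=W\nabla\f,\qquad h=g-d\f^2 .
\]
Gradients, norms, divergences and integrals refer to $g$ unless stated otherwise. For any vector $V$ we have
\begin{equation}\label{eq: h}
W^2=1+|X|^2,\qquad W^{-2}g\le h\le g,\qquad d\f(V)=W\,h(V,X).
\end{equation}

Identify the graph of $\f$ with $M$ by projection. Its upward unit normal is $\nu=e^{-\f-\rho}(W\partial_t+X)$. Its shape operator $\bar\nabla\nu$ equals $e^{-\f-\rho}A$, where
\[
A=A_\f=\nabla X+\big(W+d\rho(X)\big)I .
\]
Indeed, the shape operator for $g-dt^2$ is $\nabla X$, and the other term comes from the conformal factor. Since
\begin{equation}\label{eq: hess}
h(\nabla_VX,V')=W\Hess\f\,(V,V'),
\end{equation}
the operator $A$ is self-adjoint with respect to $h$. Note that $A$ depends only on the derivatives of $\f$.

We call $\f$ {\em admissible\,} if the eigenvalues of $A$ lie in $\Gamma_2$ everywhere. Set $H=\tr A$ and $T=HI-A$. If $\f$ is admissible, then $H>0$ and $\tr A^2<H^2$, so
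\begin{equation}\label{eq: T}
0<T<2H\,I
\end{equation}
as $h$-self-adjoint operators. Recall also that increasing the entries of a vector in $\Gamma_2$ keeps it in $\Gamma_2$ and does not decrease $\sigma_2$. Finally, put
\[
P=\Ric+(n-1)g,\qquad G=\tfrac12\tr P+P(X,X).
\]

\begin{lem}\label{lem: identities}
On any open set where $\rho=0$ the following hold:
\begin{itemize}
\item[(a)] $\scal(g_\f)=2e^{-2\f}\big(G-\sigma_2(A)\big)$,
\item[(b)] the $g_\f$-Hessian of $e^{2\f}$, viewed as an operator, is $2(WA-I)$,
\item[(c)] $\dv(e^{n\f}X)=e^{n\f}\big(H-n/W\big)$,
\item[(d)] $\dv(e^{n\f}\,TX)=e^{n\f}\big(2\sigma_2(A)-P(X,X)-(n-1)H/W+d\f(TX)\big)$.
\end{itemize}
\end{lem}

\begin{proof}
The Ricci tensor of $-dr^2+r^2g$ is the pullback of $P$, so its scalar curvature is $r^{-2}\tr P$. The Gauss equation of a spacelike hypersurface reads
\[
\scal(g_\f)=\scal(\bar g)+2\Ric_{\bar g}(\nu,\nu)-2\sigma_2(\bar\nabla\nu),
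\]
which gives (a).

The $\bar g$-Hessian of $r^2$ is $-2\bar g$. Restricting the function to the graph adds the term $\nu(r^2)\,\bar\nabla\nu=2WA$. This gives (b).

Part (c) follows from $H=\dv X+nW$ and $d\f(X)=W-1/W$.

For (d), write $TX=(\dv X)X-\nabla_XX+(n-1)WX$. The Ricci identity and the definition of $A$ give
\begin{align*}
\dv\big((\dv X)X-\nabla_XX\big)&=2\sigma_2(\nabla X)-\Ric(X,X),\\
2\sigma_2(\nabla X)&=2\sigma_2(A)-2(n-1)W\dv X-n(n-1)W^2 .
\end{align*}
Also $\dv(WX)=W\dv X+X(W)$, and
\[
X(W)=d\f(\nabla_XX)=(W-1/W)\dv X+(n-1)|X|^2-d\f(TX).
\]
Combining these formulas and substituting $\dv X=H-nW$, we get
\[
\dv(TX)=2\sigma_2(A)-P(X,X)-(n-1)\big(H/W+d\f(TX)\big),
\]
which is equivalent to (d).
\end{proof}

Parts (c) and (d) are Minkowski-type formulas, cf.~\cite{Rei}. If $\f$ is admissible, then \eqref{eq: h} and \eqref{eq: T} give
\begin{equation}\label{eq: energy}
d\f(TX)=W\,h(TX,X)\ge 0 .
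\end{equation}

The next lemma is a Lorentzian relative of the local bounds for Hessian measures in~\cite{TW}. It requires no bound on $W$.

\begin{lem}\label{lem: cap}
Let $\f$ be admissible, let $w$ be a $\frac12$-Lipschitz function on $M$, and set $\xi=\max\{\f+w,0\}$. Suppose that $\xi$ has compact support, that $\rho=0$ near the support, and that $\xi\le\ell$ for a constant $\ell$. Then
\[
\int \xi^2e^{n\f}\big(2\sigma_2(A)-P(X,X)\big)\ \le\ (n\ell+1)^2\int_{\{\xi>0\}}e^{n\f}.
\]
\end{lem}

\begin{proof}
Let $Y=\nabla w$, and work at a point of $\{\xi>0\}$ where $w$ is differentiable. We have $d\xi(X)\ge |X|^2/W-|X|/2$. This is positive if $|X|\ge1$, and so is always at least $-\frac12$. Multiplying Lemma~\ref{lem: identities}(c) by $\xi$ and integrating by parts gives
\begin{equation}\label{eq: H}
\int\xi e^{n\f}H\le(n\ell+1)\int_{\{\xi>0\}}e^{n\f}.
\end{equation}

By \eqref{eq: h}, every vector $V$ satisfies
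\[
d\xi(V)=\big(W+g(X,Y)\big)\,h(V,X)+h(V,Y).
\]
Here $W+g(X,Y)\ge W/2$ and $h(Y,Y)\le\frac14$. Completing the square for the positive form $h(T\cdot,\cdot)$ and using \eqref{eq: T}, we obtain
\[
d\xi(TX)\ge\frac W2\,h(TX,X)+h(TX,Y)\ge-\frac{h(TY,Y)}{2W}\ge-\frac H4 .
\]
Now multiply Lemma~\ref{lem: identities}(d) by $\xi^2$ and integrate by parts. By \eqref{eq: energy}, the integral to be estimated is at most
\[
\int e^{n\f}\big((n-1)\xi^2H-2\xi\,d\xi(TX)\big)\le(n\ell+1)\int\xi e^{n\f}H .
\]
Together with \eqref{eq: H}, this proves the lemma.
\end{proof}

Our graphs come from the following result of Gerhardt~\cite[Theorem 0.2]{Ger}; see also~\cite{Enz}. In its statement, principal curvatures are the eigenvalues of $\bar\nabla\nu$ for the past-directed unit normal $\nu$, and norms refer to an auxiliary Riemannian metric.

\begin{thm}[Gerhardt]\label{thm: Gerhardt}
In a globally hyperbolic Lorentzian manifold with a compact Cauchy hypersurface, let $\Omega$ be a precompact connected open set bounded by smooth connected achronal spacelike hypersurfaces $M_1$ and $M_2$, with $M_1$ in the past of $M_2$. Assume that there is a strictly convex function on $\bar\Omega$. Let $f(x,\nu)$ be a smooth function of $x\in\bar\Omega$ and of past-directed timelike vectors $\nu$ such that, for some positive constants $c_i$,
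\[
f\ge c_1,\qquad |\partial_xf|\le c_2(1+|\nu|^2),\qquad|\partial_\nu f|\le c_3(1+|\nu|).
\]
Suppose that the principal curvatures of $M_1$ and $M_2$ lie in $\Gamma_2$, that $\sigma_2\le f$ on $M_1$, and that $\sigma_2\ge f$ on $M_2$. Then $\bar\Omega$ contains a spacelike $C^{4,\alpha}$ graph over the Cauchy hypersurface whose principal curvatures lie in $\Gamma_2$ and satisfy $\sigma_2=f(x,\nu)$.
\end{thm}

\begin{cor}\label{cor: existence}
Let $M$ be closed, let $\rho$ be any smooth function on $M$, and let $t_0<t_1$. Let $\alpha_t$ be a positive function and $Q_t$ a nonnegative symmetric $2$-tensor on $M$, both smooth in $(x,t)$. If $\alpha_{t_0}\le\binom n2\le\alpha_{t_1}$, then there is a smooth admissible $\f\colon M\to[t_0,t_1]$ with
\[
\sigma_2(A)=\alpha_\f+Q_\f(X,X).
\]
\end{cor}

\begin{proof}
Declare $\partial_t$ to be past-directed. Take $\Omega=M\times(t_0,t_1)$, $M_1=\{t=t_1\}$ and $M_2=\{t=t_0\}$. Set
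\[
f=e^{-2(t+\rho)}\alpha_t+Q_t(\nu^M,\nu^M),
\]
where $\nu^M$ is the component of $\nu$ along $M$. The growth conditions hold because $f$ is quadratic in $\nu$. Constant functions have $X=0$ and $A=I$, which gives the inequalities on $M_1$ and $M_2$.

The $\bar g$-Hessian of $t$ restricts to $-g$ on the slices $\{t=\mathrm{const}\}$. Hence $e^{-kt}$ has positive definite Hessian on $\bar\Omega$ for large $k$. Thus Theorem~\ref{thm: Gerhardt} applies. The equation is elliptic at the solution by \eqref{eq: T}, so the solution is smooth.
\end{proof}

Only the existence of $\f$ will be used. No estimate from the proof of Theorem~\ref{thm: Gerhardt} enters our constants.

\section{Constructing a graph of large scalar curvature}\label{sec: well}

This section is devoted to Theorem~\ref{thm: graph}. The auxiliary constants in Steps 1--3 may depend on $(M,g)$ in an arbitrary way.

\begin{proof}[Proof of Theorem~\ref{thm: graph}]
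{\bf Step 1: Passing to a closed manifold.}
Choose a compact connected smooth domain $D\subset B_{11R}(p)$ whose interior contains the closed ball $\bar B_{10R}(p)$. Assume for now that $\partial D\neq\emptyset$. Let $N$ be the double of $D$, and extend $g|_D$ to any smooth metric on $N$, still denoted by $g$. Let $u\colon N\to[0,\infty)$ be the distance to $\partial D$ on $D$, and zero elsewhere.

If $u(x)>0$, call $v\in T_xN$ an {\em exit direction\,} if it is the initial vector of a unit speed shortest geodesic from $x$ to $\partial D$. Lemma~\ref{lem: shell} below provides numbers $5<a_1<a_2<6$ and a smooth function $\rho_1$ on $N$ such that
\begin{itemize}
\item $\rho_1=0$ near $\{u\ge 6\}$,
\item $d\rho_1(v)\ge 0$ for every exit direction $v$,
\item $d\rho_1(v)\ge 1$ for exit directions at points of $\{a_1\le u\le a_2\}$.
\end{itemize}
We will take $\rho=K'\rho_1$ for a large constant $K'$.

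On $D$ we have $P\ge\frac9{10}(n-1)g$. Use a cutoff function to choose a smooth positive definite tensor $P_0$ on $N$ that equals $P$ on $\{u\ge6\}$ and $(n-1)g$ on $\{u\le a_1\}$. Set
\[
G_0=\tfrac12\tr P_0+P_0(X,X).
\]
Then $G_0\le C_1W^2$ for a constant $C_1$ independent of $X$.

{\bf Step 2: A barrier.}
Let $s\ge 0$ be a smooth function on $[0,\max u]$ that vanishes on $[0,5]$, to be specified shortly. Put
\[
\chi(\tau)=\int_0^\tau\frac{s}{\sqrt{1+s^2}},\qquad \psi=-\chi(u).
\]
Then $\psi\le0$ on $N$, and $\psi>-1$ on $\{u\le 6\}$.

We claim that $s$ and $K'$ can be chosen with the following property. For each $x\in N$ there is a smooth function $\tilde\psi\le\psi$ near $x$, with $\tilde\psi(x)=\psi(x)$ and $|\nabla\tilde\psi|<1$, such that at $x$
\begin{equation}\label{eq: barrier}
\text{the eigenvalues of $A_{\tilde\psi}$ lie in $\Gamma_2$},\qquad\sigma_2(A_{\tilde\psi})>\tfrac12G_0 .
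\end{equation}
Here $X$, $W$ and $G_0$ are computed from $\tilde\psi$.

If $u(x)<5$, take $\tilde\psi=0$, for which $A=I$ and $\sigma_2(A)=G_0$.

Suppose $u(x)\ge5$. Let $v$ be an exit direction at $x$, and set
\[
\tilde u=u(x)-4+d\big(\,\cdot\,,\exp_x(4v)\big).
\]
Then $\tilde u\ge u$ with equality at $x$. The geodesic in the direction $v$ stays in $D$ and minimizes beyond time $4$. Hence $\tilde u$ is smooth near $x$, and $\nabla\tilde u(x)=-v$. Let $\mu_1,\dots,\mu_{n-1}$ be the eigenvalues of $\Hess\tilde u$ on $v^\perp$. Hessian and Laplacian comparison give
\[
\mu_j\le C_2,\qquad\sum_j\mu_j\le\frac{n-1}{\sqrt{10}}\,\coth\frac4{\sqrt{10}}\le\frac{n-1}2,
\]
where $C_2\ge 1$ is independent of $x$ and $v$.

Extend $s$ smoothly a little beyond $\max u$, keeping it nonnegative, and take $\tilde\psi=-\chi(\tilde u)$. Its field $X$ is $-s(\tilde u)\nabla\tilde u$, so $W=\sqrt{1+s^2}$. The eigenvalues of $A_{\tilde\psi}$ at $x$ are
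\[
\kappa_0=W-s'+s\,d\rho(v),\qquad \kappa_j=W-s\mu_j+s\,d\rho(v),\quad 1\le j\le n-1 .
\]
We define $s$ separately on three intervals.

On $[a_2,\max u]$ let $s(\tau)=e^{K(\max u-\tau)}$. Then $s\ge1$ and $W\le 2s$, so for every $K'\ge0$
\[
\kappa_0\ge KW/2,\qquad \kappa_j\ge-C_2W,\qquad \kappa_1+\dots+\kappa_{n-1}\ge W/2 .
\]
Decrease $\kappa_1,\dots,\kappa_{n-1}$, keeping each at least $-C_2W$, until their sum is $W/2$. Each then has absolute value at most $nC_2W$. The resulting vector has $\sigma_1>0$ and $\sigma_2\ge(K/4-n^4C_2^2)W^2$. Fix $K$ so large that this exceeds $C_1W^2$. By monotonicity of $\sigma_2$ on $\Gamma_2$, condition \eqref{eq: barrier} holds.

On $[5,a_1]$ choose $s$ with $s(a_1)>0$ and with $C_2s$ and $|s'|$ at most $\frac1{10}$. For every $K'\ge 0$ all the eigenvalues are at least $\frac9{10}$, while $G_0=\binom n2+(n-1)s^2$. Again \eqref{eq: barrier} holds.

On $[a_1,a_2]$ let $s$ be any positive smooth interpolation. Here $d\rho(v)\ge K'$, so all the eigenvalues tend to $+\infty$ uniformly as $K'\to\infty$, while $G_0$ does not change. A large $K'$ gives \eqref{eq: barrier}, and the claim follows.

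{\bf Step 3: Solving the equation.}
Choose a smooth positive nondecreasing function $\theta$ on $\R$ that equals $\frac12$ on $[-4R,0]$ and satisfies
\[
\theta(-4R-1)\tr P_0\le n(n-1)\le\theta(1)\tr P_0\qquad\text{on }N .
\]
Corollary~\ref{cor: existence} gives an admissible function $\f\le1$ on $N$ with
\begin{equation}\label{eq: PDE}
\sigma_2(A_\f)=\theta(\f)\,G_0 .
\end{equation}

We show that $\f\ge\psi$. Otherwise $\psi-\f$ has a positive maximum at some point $x$, and $\tilde\psi-\f$ has a local maximum there. At $x$ the functions $\f$ and $\tilde\psi$ have the same gradient, and hence the same $X$, $W$, $h$ and $G_0$. Also $\Hess\f\ge\Hess\tilde\psi$, so $A_\f\ge A_{\tilde\psi}$ by \eqref{eq: hess}. Now \eqref{eq: barrier} yields $\sigma_2(A_\f)>\frac12G_0$. On the other hand $\f(x)<\psi(x)\le0$, so $\theta(\f(x))\le\frac12$. This contradicts \eqref{eq: PDE}.

It follows that $U=\{\f<-1\}$ lies in $\{u>6\}$. So does $\bar B_{9R}(p)$, since $u\ge R$ on this ball. Therefore
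\begin{equation}\label{eq: inner}
U\subset D,\qquad\text{and}\qquad \rho=0,\ \ G_0=G\quad\text{near }\ U\cup\bar B_{9R}(p).
\end{equation}

If $\partial D=\emptyset$, then $D=M$. In that case take $N=M$, $\rho=0$ and $P_0=P$, and solve \eqref{eq: PDE} in the same way. Then \eqref{eq: inner} holds with no need for a barrier.

{\bf Step 4: The graph is low near $p$.}
Suppose that $\f>-R$ at some point of $B_R(p)$. Since $|\nabla\f|<1$, we have $\f>-3R$ on $B_R(p)$. Consider
\[
\xi=\max\big\{\f+4R-\tfrac12d(p,\cdot),\,0\big\}.
\]
Then $\xi\ge1$ on $B_R(p)$. Because $\f\le1$, the function $\xi$ is at most $5R$ and is supported in $B_{9R}(p)$.

Where $\xi>0$ we have $\f>-4R$, and hence $\theta(\f)\ge\frac12$. At such points \eqref{eq: PDE} and \eqref{eq: inner} give
\[
2\sigma_2(A)-P(X,X)\ge G-P(X,X)=\tfrac12\tr P>0 .
\]
Lemma~\ref{lem: cap} now shows that
\[
\tfrac12\,e^{-3nR}\int_{B_R(p)}\tr P\le(5nR+1)^2\,e^n\vol B_{9R}(p).
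\]
Since $P>0$, we have $|\Ric|\le\tr P+n(n-1)$. Bishop's volume comparison then yields $\int_{B_R(p)}|\Ric|\le C(n,R)$.

Take this constant as $C$ in the theorem. The hypothesis then forces $\f\le-R$ on $B_R(p)$. As $N$ is compact, (i) follows.

{\bf Step 5: Curvature of the well.}
On $U$ we have $\theta(\f)\le\frac12$ and $P\ge\frac12g$. Hence Lemma~\ref{lem: identities}(a) gives
\[
\scal(g_\f)\ge e^{-2\f}G\ge\tfrac12e^{-2\f}W^2 .
\]
Since $g_\f\ge e^{2\f}W^{-2}g$ by \eqref{eq: h}, this proves (ii). Property (iii) follows from Lemma~\ref{lem: identities}(b) and admissibility.
\end{proof}

It remains to construct the function $\rho_1$.

\begin{lem}\label{lem: shell}
There are numbers $5<a_1<a_2<6$ and a smooth function $\rho_1$ with the three properties listed in Step 1.
\end{lem}

\begin{proof}
A point is critical for $u$ if zero lies in the convex hull of its exit directions. By L.~Rifford~\cite{Rif}, the critical values of the distance to a closed smooth submanifold of a complete Riemannian manifold form a set of measure zero. The critical values in $[5,6]$ also form a closed set. Thus there are $5<a<b<6$ such that $S=\{a\le u\le b\}$ contains no critical points. By compactness there is $c\in(0,1)$ such that from each point of $S$ there issues a unit speed geodesic along which $u$ grows at rate at least $c$ for time $c$.

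We regularize $u$ as in~\cite{LL}. For small $\delta>0$ let
\[
u_\delta(x)=\max_y\Big(u(y)-\frac{d(x,y)^2}{2\delta}\Big).
\]
Since $u$ is $1$-Lipschitz, $|u_\delta-u|\le\delta$, and every maximum point $y$ lies within $2\delta$ of $x$. The function $u$ is semiconcave near $S$. So for $x$ near $S$ the function being maximized is strictly concave on $B_{3\delta}(x)$, and $y$ is unique. It follows that $u_\delta$ is $C^1$ near $S$, with $\nabla u_\delta(x)=\delta^{-1}\exp_x^{-1}y$.

Let $x\in S$, and let $v$ be an exit direction at $x$. Testing the maximum at distance $c\delta$ along the geodesic above gives $u(y)-u(x)\ge c^2\delta/2$. Semiconcavity gives
\[
u(y)-u(x)\le-g(v,\exp_x^{-1}y)+O(\delta^2),
\]
uniformly in $x$ and $v$. Hence $du_\delta(v)\le-c^2/4$ for small $\delta$. Smoothing $u_\delta$, we get a smooth function $\bar u$ on $N$, as close to $u$ as we like, with $d\bar u(v)\le-c^2/8$ for all exit directions over $S$.

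Fix $a<a'<a_1<a_2<b'<b$. Let $\beta$ be a smooth function that equals $1$ on $(-\infty,a']$, equals $0$ on $[b',\infty)$, and has negative derivative on $(a',b')$. If $\bar u$ is close enough to $u$, then a large multiple of $\beta(\bar u)$ has the required properties.
\end{proof}

\section{Proofs of the curvature bounds}\label{sec: main}

The obstruction we need is a standard consequence of~\cite{GL}. Sharp versions for closed manifolds are due to M.~Llarull~\cite{Lla} and M.~Listing~\cite{Lis}.

\begin{lem}\label{lem: index}
For each even $k$ there is $c_k>0$ with the following property. Let $Z$ be a compact Riemannian spin $k$-manifold with strictly mean convex boundary, and let $F\colon Z\to S^k$ be a smooth map that is constant near $\partial Z$. If $\scal>c_k|dF|^2$ on $Z$, then $\deg F=0$.
\end{lem}

\begin{proof}
Since $\scal>0$ and $\partial Z$ is strictly mean convex, the double $\widehat Z$ has a metric of positive scalar curvature that agrees with the given one outside an arbitrarily small neighborhood of $\partial Z$; see~\cite[Theorem 5.7]{GL} and~\cite{BH}. The double is spin. Extend $F$ by a constant over the second half. This preserves the degree and the inequality $\scal>c_k|dF|^2$.

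Fix a Hermitian bundle $E$ with connection on $S^k$ such that $\int_{S^k}\mathrm{ch}(E)\ne0$. The curvature of $F^*E$ is at most $C(k)|dF|^2$. If $c_k$ is large, the Lichnerowicz formula shows that the Dirac operator of $\widehat Z$ and its twist by $F^*E$ are both invertible. By the index theorem their indices differ by $\deg F\cdot\int_{S^k}\mathrm{ch}(E)$. Thus $\deg F=0$.
\end{proof}

\begin{thm}\label{thm: technical}
For each $n$ there are $\e>0$ and $R_0\ge20$ such that the following holds for all $R\ge R_0$. Let $M$ be a complete $n$-manifold with $\Ric\ge-\frac{n-1}{10}$ such that $B_{11R}(p)$ is spin. Suppose that $f\colon B_R(p)\to S^n$ is smooth, is constant outside a compact set, has nonzero degree, and satisfies $|df|\le\e$. Then $\int_{B_R(p)}|\Ric|\le C(n,R)$.
\end{thm}

\begin{proof}
Suppose that the integral exceeds the constant of Theorem~\ref{thm: graph}, and let $U$ and $\f$ be as in that theorem.

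{\bf Step 1: A mean convex domain.}
Choose $m\in\{2,3\}$ so that $k=n+m$ is even. Give $U\times\R^m$ the metric $g_\f+dz^2$, and consider
\[
\Phi(x,z)=e^{2\f(x)}+n|z|^2 .
\]
Let $c\in(e^{-3},e^{-2})$ be a regular value of $\Phi$, and put $Z=\{\Phi\le c\}$. This is a spin manifold with boundary. It is compact by (i) and has positive scalar curvature by (ii).

Let $J=\Hess e^{2\f}+2g_\f$. By (iii), $\tr J$ is positive and exceeds every eigenvalue of $J$. For a unit vector $(e_1,e_2)$ tangent to $U\times\R^m$, the trace of $\Hess\Phi$ over the orthogonal hyperplane is
\[
\big(\tr J-J(e_1,e_1)\big)-2\big(n-|e_1|^2\big)+2n\big(m-|e_2|^2\big)\ >\ -2n+2n(m-1)\ \ge\ 0 .
\]
Hence $\partial Z$ is strictly mean convex.

{\bf Step 2: A map to the sphere.}
Let $B'\subset\R^m$ be the ball $\{n|z|^2<\frac1{100}\}$. By (i), the set $B_R(p)\times B'$ lies in the interior of $Z$. Fix a smooth degree one map $q\colon B'\to S^m$ that is constant outside a compact set. Take the constant values of $f$ and $q$ as base points, and fix a smooth degree one map $\pi\colon S^n\times S^m\to S^k$ that collapses $S^n\vee S^m$ to a point.

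The map $F=\pi\circ(f\times q)$ extends by a constant to $Z$, and it has nonzero degree. On $B_R(p)\times B'$, properties (i) and (ii) give
\[
|dF|^2\le C(n)\big(|df|^2_{g_\f}+1\big)\le 2\,C(n)\big(\e^2+e^{-2R}\big)\scal(g_\f),
\]
and $dF=0$ elsewhere. If $\e$ is small and $R_0$ is large in terms of $n$, this contradicts Lemma~\ref{lem: index}.
\end{proof}

To produce the map $f$ we use the structure theory of noncollapsed manifolds. Set $\eta=\frac1{100n}$. Call a ball $B_r(q)$ {\em standard\,} if it has an open topological embedding into $\R^n$ that changes distances by at most $\eta r$. Standard balls are spin, because Stiefel--Whitney classes are topological invariants. If $M$ is complete with $\Ric\ge-(n-1)$ and $\vol B_1(p)\ge v$, then
\begin{equation}\label{eq: CJN}
\vol\{q\in B_2(p):\ B_r(q)\text{ is not standard}\}\le C(n,v)\,r^2\qquad\text{for all }r>0 .
\end{equation}
Indeed, by J.~Cheeger and T.~Colding~\cite[Appendix 1]{CC}, a small ball is standard if the concentric ball of twice the radius is sufficiently Gromov--Hausdorff close to a Euclidean ball, relative to its size. Noncollapsed limits have no singularities of codimension one~\cite[Section 6]{CC}. So the points where this closeness fails lie in a quantitative singular stratum of dimension $n-2$. The volume of that stratum is bounded as in \eqref{eq: CJN} by Cheeger, W.~Jiang and Naber~\cite[Theorem 1.7]{CJN}.

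\begin{lem}\label{lem: map}
Let $M$ be a complete $n$-manifold with $\Ric\ge-(n-1)$ and $\vol B_1(p)\ge v$, and let $B_1(p)$ be oriented. Then there is a smooth map $f\colon B_1(p)\to S^n$ of degree $\pm1$ that is constant outside a compact set and satisfies $|df|\le C(n,v)$.
\end{lem}

\begin{proof}
By \eqref{eq: CJN} and volume comparison, there is a standard ball $B=B_r(q)$ with $q\in B_{1/2}(p)$ and $r=r(n,v)<\frac12$. Rescale so that $r=1$, and let $\iota\colon B\to\R^n$ be the embedding, with $\iota(q)=0$.

On a maximal $\eta$-separated subset of $B$ the map $\iota$ is $2$-Lipschitz. Extend each coordinate from this subset to a $2$-Lipschitz function and smooth it. This gives a smooth map $\iota'$ with $|d\iota'|\le3\sqrt n$ and $|\iota'-\iota|<\frac1{10}$.

Fix a smooth degree one map $\kappa\colon\R^n\to S^n$ that is constant outside the ball of radius $\frac14$. The maps $\kappa\circ((1-t)\iota+t\iota')$, $t\in[0,1]$, are constant outside $B_{1/2}(q)$. Hence $\kappa\circ\iota'$ has the same degree as $\kappa\circ\iota$. That degree is $\pm1$, since $\iota$ is an open embedding whose image contains $0$. Extend $\kappa\circ\iota'$ by a constant and undo the rescaling.
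\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Suppose first that $B_{11}(p)$ is spin. Take $f$ from Lemma~\ref{lem: map}, and multiply distances by a factor $R=R(n,v)\ge R_0$ so large that $|df|\le\e$ in the new metric. The new metric has $\Ric\ge-\frac{n-1}{10}$. Theorem~\ref{thm: technical} applies to it, and scaling back gives $\int_{B_1(p)}|\Ric|\le C(n,v)$.

If only $B_2(p)$ is spin, cover $B_1(p)$ by at most $C(n)$ balls of radius $\frac1{11}$ with centers in $B_1(p)$. Their volumes are bounded below in terms of $n$ and $v$, and the concentric unit balls are spin. The previous case applies to each of them after rescaling.

If the universal cover is spin, let $\tilde p$ be a lift of $p$. The covering projection is a local isometry that maps $B_1(\tilde p)$ onto $B_1(p)$. Thus $\vol B_1(\tilde p)\ge v$, and the bound on $B_1(\tilde p)$ implies the bound on $B_1(p)$.
\end{proof}

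\begin{proof}[Proof of Corollary~\ref{cor: Yau}]
Apply Theorem~\ref{thm: main} to the metric $r^{-2}g$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: log}]
All constants in this proof depend only on $n$, $v$ and $a$. For $j\ge0$ let $E_j$ be the set of $x\in B_1(p)$ for which $j$ is the least nonnegative integer such that $B_{2^{-j}}(x)$ is spin. These sets partition $B_1(p)$.

Put $r=2^{-j-1}$, and choose a maximal $r$-separated subset $\{x_i\}$ of $E_j$. If $j\ge1$ and $y\in B_r(x_i)$, then $B_{5r}(y)$ contains the non-spin ball $B_{4r}(x_i)$, so it is not standard. By \eqref{eq: CJN}, the union of the balls $B_r(x_i)$ has volume at most $Cr^2$. For $j=0$ this bound is trivial. It follows that $\vol E_j\le C4^{-j}$ and that there are at most $Cr^{2-n}$ points $x_i$.

Each $B_{2r}(x_i)$ is spin, so Theorem~\ref{thm: main} gives $\int_{B_r(x_i)}|\Ric|\le Cr^{n-2}$ after rescaling. Hence $\int_{E_j}|\Ric|\le C$. Splitting $E_j$ according to whether $|\Ric|\le 2^j$, we obtain
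\[
\int_{E_j}\frac{|\Ric|}{\log^a(2+|\Ric|)}\le C\,2^{-j}+C\,(j+1)^{-a}.
\]
The right side is summable over $j$.
\end{proof}

\begin{rmk}
The spin assumption enters Theorem~\ref{thm: main} only through Lemma~\ref{lem: index}. A version of that lemma for all oriented manifolds, with any constant $c_k$, would remove the assumption and with it the logarithm in Corollary~\ref{cor: log}.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{thm: closed}]
The right side of the inequality is continuous in $\lambda$. So we may increase $\lambda$ slightly and assume that $\lambda>0$ and $\Ric>-(n-1)\lambda^2$. Rescale to make $\lambda=1$, so that $P>0$.

Fix $\tau>0$. Corollary~\ref{cor: existence}, with $\rho=0$ and $-t_0=t_1$ large, gives an admissible $\f$ on $M$ with
\[
2\sigma_2(A)=e^{\tau\f}\tr P+P(X,X).
\]
By Lemma~\ref{lem: identities}(a),
\[
e^{2\f}\scal(g_\f)=(1-e^{\tau\f})\tr P+P(X,X).
\]
This cannot be positive everywhere, so $\max\f\ge0$. The oscillation of $\f$ is at most $d$, and hence $\f\ge-d$.

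Integrate parts (d) and (c) of Lemma~\ref{lem: identities} over $M$. Using \eqref{eq: energy} and $W\ge1$, we get
\[
\int_Me^{(n+\tau)\f}\tr P\le(n-1)\int_Me^{n\f}H\le n(n-1)\int_Me^{n\f}.
\]
Therefore the average of $\tr P=\scal+n(n-1)$ is at most $n(n-1)e^{(n+\tau)d}$. Letting $\tau\to0$ and undoing the rescaling gives the stated inequality.
\end{proof}

\end{document}
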